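\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title[Model companionship without supercompact cardinals]{Model companionship, forcibility, and Woodin's axiom $(*)$ without supercompact cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Notation}{Notation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\BMM}{\mathsf{BMM}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\UB}{\mathsf{UB}}
\newcommand{\NS}{\mathbf{NS}}
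\newcommand{\maxUB}{\mathbf{MAX}(\mathsf{UB})}
\newcommand{\Pmax}{\mathbb{P}_{\mathrm{max}}}
\newcommand{\Sd}{\mathbb{S}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\res}{{\restriction}}
\newcommand{\ap}[1]{\langle #1\rangle}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Hull}{Hull}

\begin{document}

\begin{abstract}
Viale proved that set theory with supercompact cardinals has a model companion in a natural signature for third order arithmetic, and that the $\Pi_2$-sentences of this companion are the forcible ones. We show that class many Woodin cardinals suffice for the existence of the companion and for the characterization of Woodin's axiom $(*)$ by model completeness. One further \emph{strong} cardinal suffices for the equivalence of forcibility and consistency.

The main tool is a method for iterating stationary set preserving forcings which needs only strong cardinals. It forces $(*)$ under the above hypotheses. It also forces $\BMM^{++}$ from an inaccessible limit of strong cardinals. Hence Bounded Martin's Maximum is weaker in consistency strength than a Woodin cardinal, contrary to a conjecture of Schindler.
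\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Model companionship and its cost in large cardinals}
A theory is \emph{model complete} if every existential formula is equivalent in it to a universal one. A model complete theory $T^*$ is the \emph{model companion} of $T$ if the two theories have the same universal consequences. Following \cite{VAMC}, the companion is \emph{absolute} if they also prove the same Boolean combinations of universal sentences. We write $T_\forall$ and $T_{\forall\vee\exists}$ for these two sets of consequences of $T$.

The main result of Viale's \cite{V} (Theorem 2, in the precise form of Theorem 5) concerns a signature with symbols for $\omega_1$, the non-stationary ideal $\NS$ on $\omega_1$, and definable universally Baire sets. In this signature set theory has a model companion, and a $\Pi_2$-sentence belongs to it exactly when it can be forced to hold in $H_{\omega_2}$. The hypotheses are class many Woodin cardinals, a supercompact cardinal, and a sealing principle $\maxUB$ for the universally Baire sets. The later paper \cite{VAMC} obtains an absolute model companion from class many supercompact cardinals.

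Supercompactness enters through the theorem of Asper\'o and Schindler \cite{AS} that $\MM^{++}$ implies $(*)$. Their proof provides a stationary set preserving (SSP) forcing for each instance of $(*)$. SSP forcings cannot in general be iterated \cite{Sh}, and a supercompact cardinal is used to make them semiproper \cite{FMS}. The constructions known to us which force $(*)$ over a model of $\ZFC$ all use supercompactness or a local form of it. The same obstacle arises for Bounded Martin's Maximum. There the best upper bound known to us is $\omega+1$ Woodin cardinals, obtained by Woodin with $\Pmax$ \cite[Section 10.3]{W}. Schindler \cite{S} proved that $\BMM$ gives inner models with a strong cardinal, and conjectured that it gives one with a Woodin cardinal.

\subsection*{The signature}
$\UB$ denotes the family of universally Baire subsets of the spaces $(2^\omega)^k$. The canonical extension of $B\in\UB$ to a generic extension is again denoted by $B$.

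\begin{Notation}
For $\mathcal A\subseteq\UB$, the signature $\sigma_{\mathcal A}$ has constants for $\emptyset,\omega,\omega_1$ and a predicate symbol for each $\Delta_0$-formula of the language $\{\in,\NS\}\cup\mathcal A$.\footnote{So $\NS$ may occur within the scope of bounded quantifiers. This is needed, here as in \cite{V}, to express that an iteration is correct about stationarity.} We call $\mathcal A$ \emph{closed} if it contains every relation on $2^\omega$ definable without parameters in $(H_{\omega_1},\in,B:B\in\mathcal A)$.
\end{Notation}

\begin{Definition}
Let $T\supseteq\ZFC$ be an $\in$-theory. A set $F$ of $\in$-formulae is \emph{$T$-closed} if:
\begin{itemize}
\item $T$ proves that each $\phi\in F$ defines a universally Baire set $B_\phi$, and that in every generic extension $\phi$ defines the canonical extension of $B_\phi$;
\item each relation on $2^\omega$ defined without parameters in $(H_{\omega_1},\in,B_\phi:\phi\in F)$ is $T$-provably equal to some $B_\psi$ with $\psi\in F$.
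\end{itemize}
$\sigma_F$ is the corresponding signature, and $T_F$ is the extension of $T$ by the definitions of its symbols.
\end{Definition}

If $T$ provides class many Woodin cardinals, the definitions of the lightface projective sets form a $T$-closed family. So do those of the sets lightface definable in $L(\mathbb R)$. If $T$ contains $\maxUB$, so do those of the sets definable in $(H_{\omega_1}\cup\UB,\in)$.

\subsection*{Main results}

\begin{Theorem}\label{main}
Let $T$ extend $\ZFC+$\emph{there are class many Woodin cardinals}, and let $F$ be $T$-closed.
\begin{enumerate}
\item\label{main1} $T_F$ has an absolute model companion $T^*$.
\item\label{main2} Assume that $T$ also proves that there is a strong cardinal, or that there is a Woodin limit of Woodin cardinals. TFAE for a $\Pi_2$-sentence $\psi$ of $\sigma_F$:
\begin{enumerate}[(A)]
\item $T^*\vdash\psi$;
\item $T$ proves that some SSP forcing forces $\psi^{H_{\omega_2}}$;
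\item $T$ proves that some forcing forces $\psi^{H_{\omega_2}}$;
\item $S_{\forall\vee\exists}+\psi$ is consistent for every complete $S\supseteq T_F$.
\end{enumerate}
\end{enumerate}
\end{Theorem}

Thus $\maxUB$ is not needed, which answers a question in the last section of \cite{V} for all these signatures. The supercompact cardinal disappears from (\ref{main1}) and becomes a strong cardinal in (\ref{main2}). We have not been able to eliminate the strong cardinal from (\ref{main2}); see Section \ref{sec:questions}.

For $A\subseteq\omega_1$, let $g_A$ be the set of $\Pmax$-conditions $(M,I,a)$ having an iteration $j:M\to M^*$ of length $\omega_1$ with $j(a)=A$ which is \emph{correct}, i.e.\ $j(I)=\NS\cap M^*$. For $\mathcal A\subseteq\UB$ we consider two axioms:
\begin{itemize}
\item $(*)_{\mathcal A}$: whenever $A\subseteq\omega_1$ and $\omega_1^{L[A]}=\omega_1$, $g_A$ meets every dense subset of $\Pmax$ whose set of codes is in $\mathcal A$;
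\item $\mathcal A$-$\BMM^{++}$: $H_{\omega_2}\prec_1H_{\omega_2}^{V[G]}$ in the signature $\sigma_{\mathcal A}$ for every SSP extension $V[G]$.
\end{itemize}
$\BMM^{++}$ is the case $\mathcal A=\emptyset$; it implies $\BMM$. The next result removes $\maxUB$, the supercompact cardinal and the precipitousness of $\NS$ from the characterization in \cite[Theorem 4]{V}.

\begin{Theorem}\label{char}
Assume there are class many Woodin cardinals, and let $\mathcal A\subseteq\UB$ be closed. TFAE:
\begin{enumerate}
\item $(*)_{\mathcal A}$;
\item the $\sigma_{\mathcal A}$-theory of $H_{\omega_2}$ is model complete, equivalently it is the model companion of the $\sigma_{\mathcal A}$-theory of $V$;
\item $\mathcal A$-$\BMM^{++}$.
\end{enumerate}
For $\mathcal A$ the family of sets of reals in $L(\mathbb R)$, they are all equivalent to $(*)$.
\end{Theorem}

The last sentence rests on \cite[Theorem 2.17]{AS}: given class many Woodin cardinals, $(*)$ is equivalent to $(\mathcal P(\mathbb R)\cap L(\mathbb R))$-$\BMM^{++}$.

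Let $\nu^\dagger$ be the least fixed point of the $\beth$-function above the least Woodin cardinal greater than $\nu$. Call $\mu$ \emph{$\dagger$-strong} if there is an elementary $j:V\to M$ with critical point $\mu$, $j(\mu)>\mu^\dagger$ and $V_{\mu^\dagger}\subseteq M$.

\begin{Theorem}\label{star}
Assume there are class many Woodin cardinals and $\kappa$ is an inaccessible limit of $\dagger$-strong cardinals. This is the case if $\kappa$ is strong, or a Woodin limit of Woodin cardinals. Then there is an SSP extension in which $\kappa=\omega_2$ and both $(*)$ and $(*)_\Gamma$ hold. Here $\Gamma$ consists of the sets of the form $\{\vec x:(y,\vec x)\in E\}$, with $E\in\UB^V$ and $y$ a real of the extension.
\end{Theorem}

The method behind Theorem \ref{star} does not use Woodin cardinals.

\begin{Theorem}\label{bmm}
If $\kappa$ is an inaccessible limit of strong cardinals, there is an SSP extension in which $\kappa=\omega_2$ and $\BMM^{++}$ holds.
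\end{Theorem}

If $\delta$ is Woodin, then $V_\delta$ has an inaccessible limit of strong cardinals. So a Woodin cardinal proves the consistency of $\ZFC+\BMM^{++}$. By G\"odel's theorem, Schindler's conjecture is then unprovable in $\ZFC$, unless Woodin cardinals are inconsistent.

\subsection*{Why strong cardinals are enough}
Let $\mu$ be strong. For each $\nu<\mu$ consider a poset $r_\nu$ which collapses $2^\nu$ and then does some SSP forcing. It may be that no $r_\nu$ is semiproper. However, under a bound on their sizes, a \emph{given} countable model has semigeneric conditions for $r_\nu$ for almost all $\nu$, once $\nu$ is adjoined to it. We therefore first add, by a Prikry-type forcing, one ordinal $\nu_\gamma$ below each of $\kappa$ many strong cardinals, and then iterate the posets $r_{\nu_\gamma}$. For the models generated by a fixed name, all but finitely many steps behave like semiproper ones. This is enough to pass limit stages.

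The first observation adapts to extenders an argument from \cite{FMS}. The Prikry-type forcing is a product version of Magidor's iteration \cite{M}, studied by Fuchs \cite{GF}. Large cardinals have been spent between the steps of an iteration before, by Gitik and Shelah \cite{GS} and by Lietz \cite{L1}; the latter uses supercompact cardinals to iterate $\omega_1$-preserving forcings.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:it} proves the iteration theorem, and Section \ref{sec:bmm} derives Theorem \ref{bmm}. Neither mentions $\Pmax$.
\item Section \ref{sec:mc} proves Theorems \ref{main}(\ref{main1}) and \ref{char}. It is independent of the first two sections.
\item Section \ref{sec:star} proves Theorems \ref{star} and \ref{main}(\ref{main2}).
\item Section \ref{sec:questions} discusses what remains open.
\end{itemize}

\section{Iterating stationary set preserving forcings with strong cardinals}\label{sec:it}

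Throughout, $\omega_1$ means $\omega_1^V$, a \emph{countable ordinal} is an ordinal below it, and $\delta_Y=Y\cap\omega_1$. An \emph{SSP extension} is a set generic extension which preserves $\omega_1$ and its stationary subsets. The letter $\theta$ denotes a sufficiently large regular cardinal.

A countable $Y\prec H_\theta$ is \emph{good} for a poset $Q\in Y$ if every $b\in Q\cap Y$ has an extension which forces $\dot\xi<\delta_Y$ for all $Q$-names $\dot\xi\in Y$ for countable ordinals. Equivalently, the extension forces $\delta_{Y[\dot G]}=\delta_Y$.

\subsection{Stations and menus}

\begin{definition}
A \emph{station} is a triple $(\mu,\lambda,j)$, where $j:V\to M$ is an extender ultrapower with critical point $\mu$, $\mu<\lambda=\beth_\lambda<j(\mu)$, and $V_\lambda\subseteq M$. Its \emph{measure} is $U=\{Z\subseteq\mu:\mu\in j(Z)\}$.

A \emph{menu} for this station is a sequence $\vec r=\ap{r_\nu:\nu<\mu}$ of posets in $V_\mu$ such that:
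\begin{itemize}
\item $r_\nu=\Coll(\omega_1,2^\nu)*\dot q_\nu$, with $\dot q_\nu$ forced to be SSP;
\item $j(\vec r)(\mu)\in V_\lambda$.
\end{itemize}
\end{definition}

After forcing with a poset of size less than $\mu$, the embedding $j$ lifts, the triple is still a station, and its measure is generated by $U$.

Given a menu, let $\mathcal F$ be the set of functions from $\mu$ to $V_\mu$. For a countable $x$ with $x\cap\omega_1\in\omega_1$, let $x(\nu)=\{f(\nu):f\in x\cap\mathcal F\}$. Let $A(x)$ be the set of $\nu<\mu$ such that every $b\in r_\nu\cap x(\nu)$ has an extension forcing $\dot\xi<\delta_x$ for all $r_\nu$-names $\dot\xi\in x(\nu)$ for countable ordinals.

\begin{lemma}\label{capture}
If $x\prec H_\theta$ is countable and $\vec r,U\in x$, then $A(x)\in U$.
\end{lemma}

\begin{proof}
$A(x)$ depends only on $x\cap(\mathcal F\cup\omega_1)$. So it suffices to show that
\[
S=\{y\in[\mathcal F\cup\omega_1]^{\omega}:y\cap\omega_1\in\omega_1\text{ and }A(y)\notin U\}
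\]
is non-stationary, since $x$ then contains a club disjoint from $S$.

Suppose $S$ is stationary. Put $r^*=j(\vec r)(\mu)$ and $f^*=j(f)(\mu)$ for $f\in\mathcal F$. For $y\in S$ we have $j(y)=j[y]$ and $\mu\notin j(A(y))$. Hence there is $f_y\in y$ with $f_y^*\in r^*$ such that
\begin{equation}\label{bad}
\text{no extension of $f_y^*$ forces all names $f^*$ ($f\in y$) for countable ordinals below $\delta_y$.}
\end{equation}
This statement is absolute between $M$ and $V$. By pressing down we may assume that $f_y^*$ is the same condition $b$ for all $y\in S$.

Now $r^*=\Coll(\omega_1,2^\mu)*\dot q$, where $\dot q$ is forced to be SSP over $M$. Since $r^*\in V_\lambda\subseteq M$, it is also forced to be SSP over $V$. The collapse is $\sigma$-closed, so it keeps $S$ stationary. It gives $\mathcal F$ size $\omega_1$, and thereby turns $S$ into a stationary subset of $\omega_1$, which $\dot q$ preserves.

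So let $H\ni b$ be $V$-generic for $r^*$. In $V[H]$ some $y\in S$ is closed under the partial map sending $f$ to the value of $f^*$, defined when $f^*$ is a name for a countable ordinal. A condition in $H$ below $b$ forces this for that $y$, contradicting (\ref{bad}).
\end{proof}

\subsection{Generic choices from the menus}
For the rest of this section fix an inaccessible $\kappa$ and stations $(\mu_\gamma,\lambda_\gamma,j_\gamma)$ with measures $U_\gamma$, for $\gamma<\kappa$, such that
\[
\rho_\gamma:=\max(\omega_1,\sup_{\beta<\gamma}\mu_\beta)<\mu_\gamma<\kappa .
\]
Let $\eta_\gamma=\beth_\omega(\rho_\gamma)$, so that $\eta_\gamma<\mu_\gamma$.

For an interval $I\subseteq\kappa$, the poset $\Sd_I$ consists of the functions $s$ on $I$ such that each $s(\gamma)\subseteq(\eta_\gamma,\mu_\gamma)$ is either in $U_\gamma$ or a singleton, and the set of $\gamma$ with $s(\gamma)$ a singleton is finite. This set is the \emph{stem} of $s$. The order is pointwise inclusion, and $t\leq^*s$ means that $t\leq s$ and the stems are equal. The following are immediate.
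\begin{itemize}
\item $\Sd_{<\alpha}\cong\Sd_{<\gamma}\times\Sd_{[\gamma,\alpha)}$ and $|\Sd_{<\gamma}|\leq2^{\rho_\gamma}$.
\item Fewer than $\mu_{\min I}$ many $\leq^*$-extensions of $s$ have a common $\leq^*$-extension.
\item A generic filter is $\{s:\forall\gamma\ \nu_\gamma\in s(\gamma)\}$ for a unique sequence $\vec\nu=\ap{\nu_\gamma:\gamma\in I}$.
\item If $\ap{A_\gamma:\gamma\in I}\in V$ and each $A_\gamma\in U_\gamma$, then $\nu_\gamma\in A_\gamma$ for all but finitely many $\gamma$.
\end{itemize}
We include the proof of the Prikry property, as we need a variant of it too.

\begin{lemma}\label{prikry}
Let $s\in\Sd_I$. Every statement is decided by some $t\leq^*s$. Every name for an ordinal below $\kappa$ is bounded below $\kappa$ by some $t\leq^*s$.
\end{lemma}

\begin{proof}
Call a condition \emph{settled} if it decides the statement, respectively forces a bound on the name. Suppose that no $t\leq^*s$ is settled. We build $s^*\leq^*s$ by recursion so that for each $\gamma$:
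\begin{itemize}
\item[$(\star)_\gamma$] there are no $b\leq s^*\res\gamma$ and $t\leq^*s\res(I\setminus\gamma)$ with $b\cup t$ settled.
\end{itemize}
For $\gamma=\min I$ this is our assumption. At a limit $\gamma$, a counterexample $b\cup t$ would be a counterexample to $(\star)_{\gamma'}$ for any $\gamma'<\gamma$ above the stem of $b$.

Assume $(\star)_\gamma$. If $\gamma$ is in the stem of $s$, let $s^*(\gamma)=s(\gamma)$. Otherwise let $A$ be the set of $\nu\in s(\gamma)$ for which there are $b_\nu\leq s^*\res\gamma$ and $t_\nu\leq^*s\res(I\setminus(\gamma+1))$ with $b_\nu\cup\{(\gamma,\{\nu\})\}\cup t_\nu$ settled.

Suppose $A\in U_\gamma$. Shrink it so that $b_\nu=b$ is constant and, in the case of a statement, so is the decision. Let $t$ be a common $\leq^*$-extension of the $t_\nu$. Then $b\cup\{(\gamma,A)\}\cup t$ is settled; in the case of a name we use that $\kappa>\mu_\gamma$ is regular. This contradicts $(\star)_\gamma$. So $A\notin U_\gamma$, and $s^*(\gamma)=s(\gamma)\setminus A$ gives $(\star)_{\gamma+1}$.

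At the end no extension of $s^*$ is settled, which is absurd.
\end{proof}

\begin{corollary}\label{reduce}
Let $\gamma<\alpha\leq\kappa$, let $E$ be a poset of size less than $\mu_\gamma$, and let $\rho<\mu_\gamma$. For every $s\in\Sd_{[\gamma,\alpha)}$ and every $E\times\Sd_{[\gamma,\alpha)}$-name $\dot a$ for a subset of $\rho$, there are $t\leq^*s$ and an $E$-name $\dot a'$ such that $(1,t)\Vdash\dot a=\dot a'$.

Hence $V[\vec\nu\res\gamma]$ and $V[\vec\nu]$ have the same $H_{\mu_\gamma}$. Moreover $\kappa$ is inaccessible in $V[\vec\nu]$.
\end{corollary}

\begin{proof}
Let $t\leq^*s$ decide all the $\Sd_{[\gamma,\alpha)}$-statements ``$c\Vdash_E\xi\in\dot a$'' for $(c,\xi)\in E\times\rho$, and read off $\dot a'$. Taking $E=\Sd_{<\gamma}$ gives the second assertion, and shows that $\kappa$ remains a strong limit. Given a name for a function $f:\rho\to\kappa$, bound in the same way, for all $(c,\xi)$ at once, the value that $c$ forces on $f(\xi)$. This shows that $f$ is bounded.
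\end{proof}

\subsection{Revised countable support for a restricted class of models}
We use the Boolean form of revised countable support (RCS) \cite{UF,VAS}. An iteration is a chain $\ap{\B_\gamma}$ of complete Boolean algebras, each a complete subalgebra of the later ones, with projections $\pi_\gamma$ onto $\B_\gamma$. At a limit $\alpha$, a \emph{thread} is a sequence $p\in\prod_{\gamma<\alpha}\B_\gamma^+$ with $\pi_\beta(p(\gamma))=p(\beta)$ for $\beta<\gamma$. The algebra $\B_\alpha$ is the completion of the poset of those threads which are eventually constant, or have a coordinate forcing $\cf(\alpha)=\omega$. We use the standard fact that the quotient of an RCS iteration by a generic filter $G_\gamma\subseteq\B_\gamma$ is an RCS iteration.

The next lemma is Shelah's iteration theorem for semiproper forcing \cite{Sh}, restricted to the models which its proof actually meets.

\begin{lemma}\label{rcs}
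Let $\ap{\B_\gamma:\gamma\leq\alpha}$ be an RCS iteration in a model $W$, and let $\beta<\alpha$. Assume that for $\gamma<\alpha$, $\B_\gamma$ preserves $\omega_1$ and $\B_{\gamma+1}$ forces $|\B_\gamma|\leq\omega_1$. For $\gamma\in[\beta,\alpha)$ and generic $G_\gamma$, let $\mathcal Y(G_\gamma)$ be a family of countable elementary submodels of $H_\theta^{W[G_\gamma]}$ containing the iteration, $\gamma$ and $G_\gamma$. Assume that for all $Y\in\mathcal Y(G_\gamma)$:
\begin{enumerate}[(a)]
\item if $\gamma'\in Y\cap[\gamma,\alpha)$ and $G_{\gamma'}\supseteq G_\gamma$ is generic, then $Y[G_{\gamma'}]\in\mathcal Y(G_{\gamma'})$;
\item $Y$ is good for $\B_{\gamma+1}/G_\gamma$.
\end{enumerate}
Then every $Y\in\mathcal Y(G_\gamma)$ is good for $\B_\zeta/G_\gamma$ whenever $\zeta\in Y\cap[\gamma,\alpha]$.
\end{lemma}

\begin{proof}
We argue by induction on $\zeta$, for all $\gamma,G_\gamma,Y$ at once. Fix $b\in Y\cap(\B_\zeta/G_\gamma)^+$ and let $\delta=\delta_Y$. If $\gamma'\in Y\cap[\gamma,\zeta)$, the inductive hypothesis gives a generic $G_{\gamma'}\ni\pi_{\gamma'}(b)$ with $\delta_{Y[G_{\gamma'}]}=\delta$. By (a) we may then replace $\gamma,Y$ by $\gamma',Y[G_{\gamma'}]$. Together with (b), this settles the successor case.

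Let $\zeta$ be a limit. If $\cf(\zeta)\leq|\B_{\gamma'}|$ for some $\gamma'\in[\gamma,\zeta)$, there is such a $\gamma'$ in $Y$, and we pass to stage $\gamma'+1$. So we may assume that in $W[G_\gamma]$ either $\cf(\zeta)\leq\omega_1$, or $\cf(\zeta)>|\B_{\gamma'}|$ for all $\gamma'<\zeta$. We work in $W[G_\gamma]$ and omit ``$/G_\gamma$''.

Let $L$ be the poset of threads defining $\B_\zeta$, and let $\zeta'=\sup(Y\cap\zeta)$. If $\cf(\zeta)=\omega$, then $\zeta'=\zeta$ and $L$ contains all threads. Otherwise $\zeta'<\zeta$ and all threads in $L$ are eventually constant. In every case:
\begin{equation}\label{supeq}
\text{if }\gamma'\in Y\cap\zeta\text{ and }\delta_{Y[G_{\gamma'}]}=\delta,\text{ then }Y[G_{\gamma'}]\cap\zeta\subseteq\zeta'.
\end{equation}
Indeed, if $\cf(\zeta)\leq\omega_1$, use a cofinal map in $Y$. If not, each $\B_{\gamma'}$-name in $Y$ for an ordinal below $\zeta$ has a bound in $Y\cap\zeta$.

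Fix $\gamma=\gamma_0<\gamma_1<\dots$ in $Y$ cofinal in $\zeta'$. List as $\ap{\dot\xi_n:n<\omega}$ the $\B_\zeta$-names in $Y$ for countable ordinals. We choose $q_n\in\B_{\gamma_n}^+$ and $\B_{\gamma_n}$-names $\dot p_n$ such that $\pi_{\gamma_n}(q_{n+1})=q_n$ and $q_n$ forces:
\begin{itemize}
\item $\delta_{Y[\dot G_{\gamma_n}]}=\delta$;
\item $\dot p_n\in L\cap Y[\dot G_{\gamma_n}]$ and $\dot p_n(\gamma_n)\in\dot G_{\gamma_n}$;
\item if $n>0$, then $\dot p_n\leq\dot p_{n-1}$ and $\dot p_n$ decides $\dot\xi_{n-1}$.
\end{itemize}
Start with $q_0=1$ and some $p_0\leq b$ in $L\cap Y$. In any extension by $G_{\gamma_n}\ni q_n$, the model $Y[G_{\gamma_n}]$ is good for $\B_{\gamma_{n+1}}/G_{\gamma_n}$, by (a) and induction. So there is a condition below $p_n(\gamma_{n+1})$ keeping its intersection with $\omega_1$ equal to $\delta$. Mixing these conditions gives $q_{n+1}$. In an extension by $G_{\gamma_{n+1}}\ni q_{n+1}$, genericity gives a thread $p\leq p_n$ which decides $\dot\xi_n$ and has $p(\gamma_{n+1})\in G_{\gamma_{n+1}}$. By elementarity there is one in $Y[G_{\gamma_{n+1}}]$, and this defines $\dot p_{n+1}$. The decided value lies in $Y[G_{\gamma_{n+1}}]$, hence below $\delta$.

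Since $\cf(\zeta')=\omega$, the $q_n$ determine a condition $q\in\B_{\zeta'}^+$. It remains to see that $q$ forces each $\dot p_n$ into the generic filter. Note that $q_m\Vdash\dot p_n(\gamma_m)\in\dot G_{\gamma_m}$ for all $m\geq n$. If $\zeta'<\zeta$, then by (\ref{supeq}) the thread $p_n$ is constant from some $\gamma_m$ on, and we are done. If $\zeta'=\zeta$, let $r\leq q$ be a thread such that $r(\gamma_n)$ forces $\dot p_n=p$ for some $p\in L$. Then $r(\gamma_m)\leq p(\gamma_m)$ for all $m\geq n$, so $r\leq p$. Such $r$ are dense below $q$.
\end{proof}

\subsection{The iteration theorem}

\begin{definition}
An \emph{iteration by menus} is given in $V$ by $\Sd_{<\gamma}$-names $\dot\B_\gamma$ (for $\gamma\leq\kappa$) and $\Sd_{<\gamma}*\dot\B_\gamma$-names $\vec r^{\,\gamma}$ (for $\gamma<\kappa$) such that it is forced that:
\begin{itemize}
\item $\B_0$ is trivial, and $\B_\gamma$ is the RCS limit if $\gamma$ is a limit;
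\item $\vec r^{\,\gamma}$ is a menu for $(\mu_\gamma,\lambda_\gamma,j_\gamma)$;
\item $\B_{\gamma+1}$ is the completion of $\B_\gamma*r^\gamma_{\nu_\gamma}$.
\end{itemize}
We write $g_\gamma$ for the generic $\vec\nu\res\gamma*G_\gamma$.
\end{definition}

The point is that the $\gamma$-th menu is chosen in $V[g_\gamma]$, without knowledge of $\nu_\gamma$. By induction $|\B_\gamma|\leq2^{2^{\rho_\gamma}}<\eta_\gamma$ in $V[\vec\nu\res\gamma]$. So the $\gamma$-th station survives to $V[g_\gamma]$, and $\B_{\gamma+1}$ collapses $|\B_\gamma|$ to $\omega_1$. By Corollary \ref{reduce}, $\ap{\B_\gamma:\gamma\leq\alpha}$ is an RCS iteration in $V[\vec\nu\res\alpha]$ and in $V[\vec\nu]$.

\begin{theorem}\label{iteration}
For any iteration by menus, $V[g_\kappa]$ is an SSP extension of $V[g_\beta]$ for every $\beta<\kappa$. In $V[g_\kappa]$ we have $\kappa=\omega_2$, and every subset of $\omega_1$ belongs to some $V[g_\beta]$ with $\beta<\kappa$.
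\end{theorem}

\begin{proof}
We show by induction on $\alpha\leq\kappa$ that $\B_\alpha/G_{\beta_0}$ is SSP in $V[\vec\nu\res\alpha][G_{\beta_0}]$ for all $\beta_0<\alpha$. By Corollary \ref{reduce}, the statement for $\alpha$ persists when more of $\vec\nu$ is added. The successor step is clear.

Let $\alpha$ be a limit and $W=V[\vec\nu\res\alpha]$. Fix $G_{\beta_0}$, a stationary $S\subseteq\omega_1$ in $W[G_{\beta_0}]$, a condition $b\in\B_\alpha$ with $\pi_{\beta_0}(b)\in G_{\beta_0}$, and a $\B_\alpha$-name $\dot h\in W$ for a function from $\omega_1$ to $\omega_1$. It suffices to find a generic $G_\alpha\supseteq G_{\beta_0}\cup\{b\}$ for which some infinite $\delta\in S$ is closed under $h$.

Let $z\in V$ code $\alpha$, the measures, the names which make up the iteration, and $\Sd_{<\alpha}$-names for $b$ and $\dot h$. Hulls are taken in $(H_\theta^V,\in,<)$ for a well-order ${<}\in V$. For $\gamma<\alpha$ define in $V$
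\begin{align*}
Z_\gamma&=\Hull(\{z\}\cup\omega_1\cup(\gamma+1)),\\
\mathcal X_\gamma&=\{X\prec(H_\theta,\in,<):X\text{ is countable and }\{z,\gamma\}\subseteq X\subseteq Z_\gamma\}.
\end{align*}
Both sets have size less than $\mu_\gamma$. By Lemma \ref{capture} in $V[g_\gamma]$ and the completeness of $U_\gamma$, there is $A_\gamma\in U_\gamma$ such that:
\begin{enumerate}[(i)]
\item $A_\gamma$ is contained in every member of $U_\gamma\cap Z_\gamma$;
\item for all $X\in\mathcal X_\gamma$ it is forced that $A_\gamma\subseteq A(X[g_\gamma])$, the latter computed for the menu $\vec r^{\,\gamma}$.
\end{enumerate}
The sequence $\ap{A_\gamma:\gamma<\alpha}$ is in $V$. So there is $\beta\in[\beta_0,\alpha)$ with $\nu_\gamma\in A_\gamma$ for all $\gamma\in[\beta,\alpha)$. For such $\gamma$ let
\[
\mathcal Y(G_\gamma)=\{X[\vec\nu\res\alpha*G_\gamma]:X\in\mathcal X_\gamma\}.
\]

\begin{claim}
These families satisfy (a) and (b) of Lemma \ref{rcs}.
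\end{claim}

\begin{proof}
Let $Y=X[\vec\nu\res\alpha*G_\gamma]$ with $X\in\mathcal X_\gamma$.

(a) Given $\gamma'\in Y\cap[\gamma,\alpha)$, let $X'=\Hull(X\cup\{\gamma'\})$, a member of $\mathcal X_{\gamma'}$. Each element of $X'$ is the value at $\gamma'$ of a function in $X$, so $X'\subseteq Y$. Hence $X'[\vec\nu\res\alpha*G_{\gamma'}]\subseteq Y[G_{\gamma'}]$. Conversely, an element of $Y[G_{\gamma'}]$ has an $\Sd_{<\alpha}*\dot\B_{\gamma'}$-name definable from $\gamma'$ and members of $X$. So the two models are equal.

(b) Let $x=X[g_\gamma]$, so that $x\subseteq Y$. We first show that
\begin{equation}\label{seed}
Y\cap H_{\mu_\gamma}\subseteq x(\nu_\gamma).
\end{equation}
The forcing $\Sd_{<\alpha}*\dot\B_\gamma$ is equivalent to $E\times\Sd_{(\gamma,\alpha)}$, where $E=(\Sd_{<\gamma}*\dot\B_\gamma)\times\Sd_{\{\gamma\}}$ has size less than $\mu_{\gamma+1}$. Let $a\in Y\cap H_{\mu_\gamma}$, and let $\dot a\in X$ name a subset of $\mu_\gamma$ coding $a$. Apply Corollary \ref{reduce} inside $X$. We get $t\in X\cap\Sd_{(\gamma,\alpha)}$ with empty stem and an $E$-name $\dot a'\in X$ with $(1,t)\Vdash\dot a=\dot a'$.

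For $\gamma'\in(\gamma,\alpha)$ we have $t,\gamma'\in Z_{\gamma'}$, so $t(\gamma')\in U_{\gamma'}\cap Z_{\gamma'}$. By (i), $\nu_{\gamma'}\in t(\gamma')$. Thus $t$ is in the generic filter. Let $f(\nu)$ be the element of $V_{\mu_\gamma}$ coded by the value of $\dot a'$ under $g_\gamma$ and $\nu$, or $\emptyset$ if there is none. Then $f\in x$ and $f(\nu_\gamma)=a$. This proves (\ref{seed}).

The conditions of $r^\gamma_{\nu_\gamma}$, and its nice names for countable ordinals, lie in $H_{\mu_\gamma}$. This structure is the same in $V[g_\gamma]$ and $W[G_\gamma]$. By (ii), $\nu_\gamma\in A(x)$. As $\delta_x\leq\delta_Y$, (\ref{seed}) shows that $Y$ is good for $r^\gamma_{\nu_\gamma}$.
\end{proof}

Take $G_\beta\supseteq G_{\beta_0}$ with $\pi_\beta(b)\in G_\beta$. By induction $S$ is stationary in $W[G_\beta]$. There the models
\[
Y_\delta=\Hull(\{z,\beta\}\cup\delta)[\vec\nu\res\alpha*G_\beta]\qquad(\delta<\omega_1)
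\]
form a continuous chain in $\mathcal Y(G_\beta)$. Pick $\delta\in S$ with $Y_\delta\cap\omega_1=\delta$. By Lemma \ref{rcs}, $Y_\delta$ is good for $\B_\alpha/G_\beta$. Since $b,\dot h\in Y_\delta$, some extension of $b$ in this quotient forces that $\delta$ is closed under $\dot h$. This completes the induction.

By Corollary \ref{reduce}, $V[\vec\nu][G_\beta]$ is a generic extension of $V[g_\beta]$ with no new subsets of $\omega_1$. This gives the first assertion. In $V[\vec\nu]$ the cardinal $\kappa$ is inaccessible, each $\B_\gamma$ with $\gamma<\kappa$ has size less than $\kappa$, and direct limits are taken at $\kappa$ and at all ordinals of cofinality $\omega_1$. So $\B_\kappa$ is $\kappa$-cc \cite[Theorem 16.30]{J}. The remaining assertions follow, since all cardinals between $\omega_1$ and $\kappa$ are collapsed.
\end{proof}

In the applications we fix in $V$ a map from $\kappa$ to $V_\kappa$ taking each value unboundedly often. If its value at $\gamma$ is a pair $(\beta,\dot t)$, with $\beta\leq\gamma$ and $\dot t$ an $\Sd_{<\beta}*\dot\B_\beta$-name, we say that stage $\gamma$ \emph{handles} the value of $\dot t$. By Theorem \ref{iteration}, every finite tuple of elements of $V_\kappa^V$ and subsets of $\omega_1$ in $V[g_\kappa]$ is handled at some stage.

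\section{Bounded Martin's Maximum from strong cardinals}\label{sec:bmm}

\begin{proof}[Proof of Theorem \ref{bmm}]
A \emph{task} is a statement $\phi(A)$, with $\phi$ an existential $\sigma_\emptyset$-formula and $A\subseteq\omega_1$. A true task remains true in SSP extensions. By coding, $\BMM^{++}$ says that every task forced by some SSP poset is true.

A \emph{$\nu$-witness} for a task is a $\Coll(\omega_1,2^\nu)$-name for an SSP poset forcing the task. Being a $\nu$-witness is absolute to any $V_\lambda$ with $\lambda=\beth_\lambda$ which contains $\nu$ and the name. For $\nu<\mu$, the product $\Coll(\omega_1,2^\nu)\times\Coll(\omega_1,2^\mu)$ is equivalent to $\Coll(\omega_1,2^\mu)$. So a $\mu$-witness in $V_\lambda$ yields a $\nu$-witness in $V_\lambda$.

Choose strong cardinals $\mu_\gamma<\kappa$ with $\rho_\gamma<\mu_\gamma$. Choose $\lambda_\gamma=\beth_{\lambda_\gamma}>\mu_\gamma$ so large that, in every extension by a poset in $V_{\mu_\gamma}$, each task with a $\mu_\gamma$-witness has one of rank less than $\lambda_\gamma$. Then choose $j_\gamma$ making $(\mu_\gamma,\lambda_\gamma,j_\gamma)$ a station.

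We define the menu at stage $\gamma$ in $V[g_\gamma]$, omitting the index $\gamma$ from $\mu,\lambda,j$. Suppose the stage handles a task which has a $\mu$-witness. Then for each $\nu\leq\mu$ the task has a $\nu$-witness of rank less than $\lambda<j(\mu)$ in $M[g_\gamma]$. By elementarity, for each $\nu<\mu$ it has a $\nu$-witness of rank less than $\mu$. Let $\dot q_\nu$ be one of least rank. By elementarity again $j(\vec r)(\mu)$ has rank less than $\lambda$, so we have a menu. In all other cases let every $\dot q_\nu$ be trivial.

Now let a task be forced by an SSP poset over $V[g_\kappa]$, and let stage $\gamma$ handle it. Suppose it has no $\mu_\gamma$-witness in $V[g_\gamma]$. Then step $\gamma$ is just a $\sigma$-closed collapse, and step $\gamma+1$ begins by collapsing a cardinal above $2^{\mu_\gamma}$. Together they add a $V[g_\gamma]$-generic $H\subseteq\Coll(\omega_1,2^{\mu_\gamma})$ with $\sigma$-closed quotient. By Theorem \ref{iteration}, $V[g_\kappa]$ is an SSP extension of $V[g_\gamma][H]$. So the task is forced by an SSP poset over $V[g_\gamma][H]$. By the homogeneity of the collapse it has a $\mu_\gamma$-witness, a contradiction.

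Hence the task is true in $V[g_{\gamma+1}]$, and by Theorem \ref{iteration} it is true in $V[g_\kappa]$.
\end{proof}

\section{Model companionship for the theory of $H_{\aleph_2}$ from Woodin cardinals}\label{sec:mc}

In this section we assume that there are class many Woodin cardinals.

\subsection{Background on $\Pmax$ and universally Baire sets}
Our reference for $\Pmax$ is \cite{LH}. A condition $(M,I,a)$ is \emph{$B$-iterable} if $B\cap M\in M$ and $j(B\cap M)=B\cap M^*$ for every iteration $j:M\to M^*$ of length at most $\omega_1$. This property is definable in $(H_{\omega_1},\in,B)$. We view such a condition as a structure for $\sigma_{\{B\}}$, interpreting $\NS$ by $I$ and $B$ by $B\cap M$. The same conventions apply to finitely many sets $\vec B$.

We use Levy absoluteness in the form $H_{\omega_2}\prec_1V$ for $\sigma_\UB$. The usual proof applies, since the collapse of a hull containing $\omega_1+1$ fixes all subsets of $\omega_1$ in it. If $V[G]$ is an SSP extension, then $V$ is a $\sigma_{\UB^V}$-substructure of $V[G]$.

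\begin{fact}[Woodin; see {\cite[Chapter 3]{LT}}, {\cite[Section 3]{V}}]\label{ub}
Let $\vec B\in\UB$. For every generic extension, $(H_{\omega_1},\in,\vec B)\prec(H_{\omega_1}^{V[G]},\in,\vec B)$. Each relation on reals definable in $(H_{\omega_1},\in,\vec B)$ is universally Baire, and its canonical extension has the same definition.

Moreover $\mathbb R^\#$ is universally Baire, its canonical extension is the $\mathbb R^\#$ of the extension, and each set of reals in $L(\mathbb R)$ is a continuous preimage of it.
\end{fact}

\begin{fact}\label{pmax}\leavevmode
\begin{enumerate}
\item Every $\Pmax$-condition has a correct iteration of length $\omega_1$ \cite[Lemma 2.8]{LH}.
\item If $\delta$ is Woodin, a semiproper poset of size $\delta$ forces that $\NS$ is saturated, $\MA_{\omega_1}$ holds, and $2^{\aleph_1}=\aleph_2=\delta$ (Shelah; see \cite[Chapter XVI]{Sh}, \cite{W}).
\item Assume $\NS$ is saturated, $\MA_{\omega_1}$ holds, $\lambda$ is inaccessible, $A\subseteq\omega_1$, and $\omega_1^{L[A,y]}=\omega_1$ for some real $y$. Then, after forcing with $\Coll(\omega,\lambda)$, $(V_\lambda,\NS,A)$ is a $\Pmax$-condition which is $B$-iterable for all $B\in\UB^V$ (see \cite[Lemmas 1.5, 1.6]{LH} and \cite[Section 5]{V}).
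\end{enumerate}
\end{fact}

The next fact is the main construction of \cite{AS}. For other expositions see \cite{VA} and \cite[Section 5.2]{L2}.

\begin{fact}[Asper\'o, Schindler]\label{as}
Assume that $\NS$ is saturated, $2^{\aleph_1}=\aleph_2$, and $\MA_{\omega_1}$ and $\Diamond_{\omega_3}$ hold. Let $A\subseteq\omega_1$ with $\omega_1^{L[A]}=\omega_1$, and let $D\subseteq\Pmax$ be dense and universally Baire in the codes. Then some SSP poset of size $\aleph_3$ forces $g_A\cap D\neq\emptyset$.
\end{fact}

\begin{corollary}\label{step}
Let $A,D$ be as in Fact \ref{as}, with no assumption beyond class many Woodin cardinals, and let $\delta$ be Woodin. Some SSP poset of size less than $\beth_\omega(\delta)$ forces $g_A\cap D\neq\emptyset$.
\end{corollary}

\begin{proof}
Force as in Fact \ref{pmax}(2). Then add a Cohen subset of $\omega_3$, which gives $\Diamond_{\omega_3}$ and adds no subsets of $\omega_2$. The set $D$ remains dense by Fact \ref{ub}, so Fact \ref{as} applies.
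\end{proof}

Note that ``$g_A\cap D\neq\emptyset$'' is expressed by an existential formula about $A$, in any of our signatures which has a predicate for the codes of $D$.

\subsection{Existential definitions of universal formulae}
Let $\phi(v)$ be an existential formula with universally Baire predicates $\vec B$. Define
\begin{align*}
Y_\phi&=\{(M,I,a)\in\Pmax:(M,I,a)\text{ is $\vec B$-iterable and }M\models\phi(a)\},\\
N_\phi&=\{p\in\Pmax:\text{no }q\leq p\text{ is in }Y_\phi\}.
\end{align*}
Both sets are definable without parameters in $(H_{\omega_1},\in,\vec B)$, and $Y_\phi\cup N_\phi$ is dense. The next lemma is the usual argument for the $\Pi_2$-maximality of $\Pmax$; compare \cite{W,AS14}.

\begin{lemma}\label{YN}
Let $A\subseteq\omega_1$ with $\omega_1^{L[A,y]}=\omega_1$ for some real $y$. (This is automatic if $g_A\neq\emptyset$.)
\begin{enumerate}
\item If $g_A\cap Y_\phi\neq\emptyset$, then $\phi(A)$ holds.
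\item If $\phi(A)$ holds, then $Y_\phi\neq\emptyset$ and $g_A\cap N_\phi=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The last model of a correct iteration of a $\vec B$-iterable condition is a substructure of $V$. In our case it satisfies $\phi(A)$ by elementarity.

(2) Pass to an SSP extension $V'$ as in Fact \ref{pmax}(2). There $\phi(A)$ still holds, and correct iterations from $V$ are still correct. Let $\lambda$ be inaccessible in $V'$. After collapsing $\lambda$, the condition $(V'_\lambda,\NS^{V'},A)$ is in $Y_\phi$ and extends every $p\in g_A^V$. By Fact \ref{ub}, $Y_\phi$ is non-empty in $V$, and each $p\in g_A$ has an extension in $Y_\phi$ in $V$.
\end{proof}

We recover the generic invariance theorem \cite[Theorem 3]{V} for our signatures.

\begin{corollary}\label{inv}
The universal $\sigma_{\UB^V}$-sentences true in $V$ are the same as those true in any generic extension.
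\end{corollary}

\begin{proof}
By Lemma \ref{YN} and Fact \ref{pmax}(1), an existential sentence $\phi$ holds if and only if $Y_\phi\neq\emptyset$. Now apply Fact \ref{ub}.
\end{proof}

Fix a standard $\Sigma_1$ coding of finite tuples from $H_{\omega_2}$ by subsets of $\omega_1$, which reads only the even ordinals. Every such tuple then has a code $A$ with $\omega_1^{L[A]}=\omega_1$. For an existential formula $\phi(\vec x)$, let $\hat\phi(v)$ be the existential formula ``$v$ codes a tuple satisfying $\phi$''. Put $D_\phi=Y_{\hat\phi}\cup N_{\hat\phi}$ and
\[
\theta_\phi(\vec x)\ :\equiv\ \exists A\,(A\text{ codes }\vec x\ \wedge\ g_A\cap N_{\hat\phi}\neq\emptyset).
\]
If $\phi$ belongs to the signature of a closed family, then $\theta_\phi$ is an existential formula of the same signature. Lemma \ref{YN} gives:
\begin{gather}
\theta_\phi(\vec x)\text{ implies }\neg\phi(\vec x);\label{one}\\
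\text{if $A$ codes $\vec x$ and $g_A\cap D_\phi\neq\emptyset$, then }\phi(\vec x)\vee\theta_\phi(\vec x).\label{two}
\end{gather}
Let $\Delta$ be the set of sentences $\forall\vec x\,(\neg\phi(\vec x)\leftrightarrow\theta_\phi(\vec x))$, for $\phi$ existential in the signature at hand. Any theory containing $\Delta$ is model complete.

\subsection{Proof of Theorem \ref{char}}
The two formulations of (2) are equivalent by Levy absoluteness.
\begin{description}
\item[(1) implies (2)] By (\ref{one}), (\ref{two}) and Levy absoluteness, $H_{\omega_2}\models\Delta$.
\item[(2) implies (3)] Let $V[G]$ be an SSP extension. Then $H_{\omega_2}^{V[G]}$ is a superstructure of $H_{\omega_2}$ with the same universal theory, by Corollary \ref{inv}. A model of a model complete theory is $\Sigma_1$-elementary in any such superstructure.
\item[(3) implies (1)] By Corollary \ref{step}, each instance of $(*)_{\mathcal A}$ is an existential statement which holds in some SSP extension.
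\end{description}
The final sentence follows from Fact \ref{ub} and \cite[Theorem 2.17]{AS}.\qed

\subsection{Proof of Theorem \ref{main}(\ref{main1})}
Let $T^*=(T_F)_{\forall\vee\exists}+\Delta$. This theory is model complete. It suffices to show that $S_{\forall\vee\exists}+\Delta$ is consistent for each complete $S\supseteq T_F$.

Let $\mathcal M$ be an existentially closed model of $S_\forall$, and embed it into some $\mathcal V\models S$. Then $\mathcal M\prec_1\mathcal V$, so $\mathcal M\models S_{\forall\vee\exists}$. In particular $\mathcal M$ satisfies (\ref{one}), which is universal.

Fix an existential $\phi$ and $\vec x\in\mathcal M$. Inside $\mathcal V$, collapse the transitive closure of $\vec x$ to $\omega_1$ by a $\sigma$-closed forcing, choose a code $A$ for $\vec x$ with $\omega_1^{L[A]}=\omega_1$, and apply Corollary \ref{step} to $A$ and $D_\phi$. By (\ref{two}) this gives an SSP complete Boolean algebra $\mathsf C$ of $\mathcal V$ which forces $\phi(\vec x)\vee\theta_\phi(\vec x)$.

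Let $\mathcal V'$ be the quotient of the Boolean valued model $\mathcal V^{\mathsf C}$ by an ultrafilter. Since $\mathsf C$ is SSP and $F$ is $T$-closed, the check names embed $\mathcal V$ as a $\sigma_F$-substructure of $\mathcal V'$. By Corollary \ref{inv}, $\mathcal V'\models S_\forall$. As $\mathcal M$ is existentially closed, it satisfies $\phi(\vec x)\vee\theta_\phi(\vec x)$. Hence $\mathcal M\models\Delta$.\qed

\section{Forcibility versus consistency from a strong cardinal}\label{sec:star}

\subsection{Proof of Theorem \ref{star}}
If $V_{\mu^\dagger}\subseteq M$, then $M$ computes $\mu^\dagger$ correctly. Consequently a $\dagger$-strong cardinal $\mu$ is closed under $\nu\mapsto\nu^\dagger$, since $j(\nu^\dagger)\leq\mu^\dagger<j(\mu)$ for $\nu<\mu$.

We first check the two sufficient conditions on $\kappa$. Let $\kappa$ be strong. Take an extender witnessing that $\kappa$ is $\dagger$-strong, and then $j:V\to M$ with critical point $\kappa$ such that $M$ contains this extender and $V_{\kappa^\dagger}$. Then $\kappa$ is $\dagger$-strong in $M$, so it is a limit of $\dagger$-strong cardinals. If $\kappa$ is a Woodin limit of Woodin cardinals, apply the definition of Woodinness to the functions $\nu\mapsto\max(\nu,\xi)^\dagger$ for $\xi<\kappa$.

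Now choose $\dagger$-strong cardinals $\mu_\gamma<\kappa$ with $\rho_\gamma<\mu_\gamma$, and stations $(\mu_\gamma,\mu_\gamma^\dagger,j_\gamma)$. The operation $\dagger$ is always the one computed in $V$.

Suppose that stage $\gamma$ handles a triple $(A,E,y)$ such that, in $V[g_\gamma]$:
\begin{itemize}
\item $A\subseteq\omega_1$ and $\omega_1^{L[A]}=\omega_1$;
\item $E\in\UB^V$, $y$ is a real, and the section of $E$ at $y$ codes a dense set $D\subseteq\Pmax$.
\end{itemize}
For $\nu\in(\eta_\gamma,\mu_\gamma)$, the least Woodin cardinal $\delta>\nu$ of $V$ remains Woodin after forcing with $\Coll(\omega_1,2^\nu)$ over $V[g_\gamma]$. By Corollary \ref{step} there is a name $\dot q_\nu$, of rank less than $\nu^\dagger$, for an SSP poset forcing $g_A\cap D\neq\emptyset$. In all other cases let $\dot q_\nu$ be trivial. Each $r_\nu$ has rank less than $\nu^\dagger<\mu_\gamma$, so $j_\gamma(\vec r)(\mu_\gamma)$ has rank less than $\mu_\gamma^\dagger$. Thus we have defined an iteration by menus.

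Let $A$ and $D$ give an instance of $(*)_\Gamma$ in $V[g_\kappa]$, with $D$ coded by the section of $E$ at $y$. Some stage $\gamma$ handles $(A,E,y)$. By Fact \ref{ub} the section codes a dense set already in $V[g_\gamma]$. So $g_A\cap D\neq\emptyset$ holds in $V[g_{\gamma+1}]$, and by Theorem \ref{iteration} it holds in $V[g_\kappa]$.

Finally, by Fact \ref{ub}, in $V[g_\kappa]$ the family $\Gamma$ contains all sets of reals in $L(\mathbb R)$. So $(*)$ holds there by Theorem \ref{char}.\qed

\subsection{Proof of Theorem \ref{main}(\ref{main2})}
\begin{description}
\item[(A) implies (B)] Argue in $T$, and let $V[G]$ be given by Theorem \ref{star}. By Corollary \ref{inv} and Levy absoluteness, $H_{\omega_2}^{V[G]}$ satisfies the same universal $\sigma_F$-sentences as $V$. By $(*)_\Gamma$, (\ref{one}) and (\ref{two}), it satisfies each axiom of $\Delta$. So it satisfies the finitely many axioms of $T^*$ needed to derive $\psi$.

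\item[(B) implies (C)] Trivial.

\item[(C) implies (D)] Let $\mathcal V\models S$. Take the quotient by an ultrafilter of a Boolean extension of $\mathcal V$ forcing $\psi^{H_{\omega_2}}$. Its $H_{\omega_2}$ satisfies $\psi$. It satisfies $S_{\forall\vee\exists}$ by Corollary \ref{inv} and Levy absoluteness.

\item[(D) implies (A)] Let $\mathcal M\models T^*$. By compactness there is a complete $S\supseteq T_F$ with $\mathcal M\models S_{\forall\vee\exists}$. Let $\mathcal N\models S_{\forall\vee\exists}+\psi$. As $\mathcal M$ and $\mathcal N$ have the same universal theory, $\mathcal M$ embeds into an elementary extension $\mathcal N'$ of $\mathcal N$. Since $T^*$ is model complete, $\mathcal M\prec_1\mathcal N'$. So the $\Pi_2$-sentence $\psi$ holds in $\mathcal M$.\qed
\end{description}

\section{Some questions and comments}\label{sec:questions}

\subsection*{Can the strong cardinal be dropped from Theorem \ref{main}(\ref{main2})?}
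One would like class many Woodin cardinals to be the only hypothesis. We do not know whether this is possible. The extra assumption is used only for (A) implies (B), where an inaccessible limit of $\dagger$-strong cardinals suffices. The equivalence of (A) and (D), and the implication from (C) to them, hold without it.

The obstacle is the size of the poset in Corollary \ref{step}. It exceeds the next Woodin cardinal, so our stations have to be strong past a Woodin cardinal. Can that poset always be chosen of size less than the least Woodin cardinal?

\subsection*{What is the exact consistency strength of $\BMM$?}
By \cite{S} and Theorem \ref{bmm}, the strengths of both $\BMM$ and $\BMM^{++}$ lie between one strong cardinal and an inaccessible limit of strong cardinals. We do not know whether either bound is sharp.

\end{document}
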